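\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\fluct}{\operatorname{fluct}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Polyanalytic ensembles at fractional filling]{Polyanalytic ensembles at fractional filling:\\ a central limit theorem for Jain's composite fermion states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The full polyanalytic ensemble of order $m$ describes fermions filling $m$ Landau levels. Multiplying its Slater determinant by the $k$-th power of the Vandermonde determinant gives Jain's composite fermion state with filling factor $\nu=m/(km+1)$. For $m\geq2$, neither determinantal methods nor the plasma analogy apply to this state. For all $m,k\geq1$, we prove that its linear statistics on the sphere are asymptotically Gaussian, with variance $\nu$ times the Dirichlet energy. We also prove the perfect screening sum rule for the static structure factor, with a power rate. The proof combines a cutting and gluing theorem for the partition function with an approximate convexity of the free energy.
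\end{abstract}

\maketitle

\section{Introduction}

The polyanalytic Ginibre ensembles \cite{HH13} are the position distributions of free fermions occupying several Landau levels. The full ensemble of order $m$ is the integer quantum Hall state with filling factor $m$, and this integer can be read off from its fluctuations. Indeed, Haimi and Wennman \cite{HW19} proved that its linear statistics are asymptotically Gaussian, with $m$ times the variance found by Rider and Vir\'ag \cite{RV07} for $m=1$. Jung and Sato \cite{JS26} recently constructed $q$-deformations of these ensembles and found the same covariance, although the density changes. For Landau levels on compact manifolds, see \cite{RV07b,Be18,Ko26}. All of these results rest on the determinantal structure.

It is natural to ask whether the variance still equals the filling factor times the Dirichlet energy when the particles interact and the filling factor is a fraction. Laughlin's state \cite{La83} is a Coulomb gas, and for Coulomb gases the answer is given by the central limit theorem of Lebl\'e and Serfaty \cite{LS18} and of Bauerschmidt, Bourgade, Nikula and Yau \cite{BBNY19}. The principal series $1/3,2/5,3/7,\dots$ of the fractional quantum Hall effect, however, is described by Jain's wave functions \cite{Ja89,Ja07}. These are products of a polyanalytic Slater determinant and a Jastrow factor. Beyond the first member of the series, they come with neither a correlation kernel nor a pair interaction. Their Gaussian long-distance behavior is predicted by Chern--Simons theory \cite{LF92}, and their structure factors have been computed numerically \cite{KJG97,DB24}. To our knowledge, no central limit theorem has been proved for them.

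In this paper we prove such a theorem for the whole series, in Haldane's spherical geometry \cite{Ha83}.

\subsection{The Jain ensembles}

We identify the unit sphere $\mathbb{S}^2$ with $\mathbb{C}\cup\{\infty\}$. Let $dA$ be the Lebesgue measure divided by $\pi$, and let $d\sigma=(1+|z|^2)^{-2}dA$ be the uniform probability measure. Fix integers $m,k\geq1$ and put
\[
N=mn,\qquad \kappa=km+1,\qquad \nu=\frac{m}{\kappa}.
\]
As in \cite{HH13,JS26}, the one-particle space is
\[
\mathcal{P}_n=\operatorname{span}\{z^j\overline z^r:0\leq j<n,\ 0\leq r<m\}.
\]
Let $\Phi_n(z_1,\dots,z_N)=\det(z_i^j\overline z_i^r)$ be its Slater determinant, and let $\Delta=\prod_{i<j}(z_j-z_i)$. The \emph{Jain state} is $\Psi_n=\Phi_n\Delta^k$, and the \emph{Jain ensemble} is the probability measure
\begin{equation}\label{eq:law}
d\mathbb{P}_n=\frac1{Z_n}|\Psi_n|^2\prod_{i=1}^N\frac{d\sigma(z_i)}{(1+|z_i|^2)^{B}},\qquad B=n+m-2+k(N-1).
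\end{equation}
This is the unprojected composite fermion state with $m$ filled levels and total magnetic flux $2Q=n-m+k(N-1)$, so that $N/2Q\to\nu$. The particles are fermions for even $k$ and bosons for odd $k$. The choice $m=k=2$ gives $\nu=2/5$.

The group $SU(2)$ acts on $\mathcal{P}_n$ with determinant one, through the tensor product of its representations of dimensions $n$ and $m$. Hence $\mathbb{P}_n$ is invariant under rotations of the sphere, and each particle has law $\sigma$.

\subsection{Main results and discussion}

For a real-valued function $f$ on the sphere, we write
\[
X(f)=\sum_{i=1}^Nf(z_i),\qquad \fluct_n(f)=X(f)-N\int f\,d\sigma,
\]
and we use the Dirichlet seminorm
\[
\|f\|_{H^1}^2=\int_{\mathbb{C}}|\dbar f|^2\,dA=\int_{\mathbb{S}^2}|\nabla f|^2\,d\sigma .
\]

\begin{theorem}\label{thm:CLT}
Fix $m,k\geq1$, and let $f$ be a real-valued function in the Sobolev space $H^2(\mathbb{S}^2)$, for instance a $C^2$ function. Then
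\[
\fluct_n(f)\longrightarrow\mathcal{N}\Big(0,\frac{m}{km+1}\|f\|_{H^1}^2\Big)
\]
in distribution as $n\to\infty$, and the variances converge as well.
\end{theorem}

By linearity, the same holds jointly for finitely many test functions. In other words, the logarithmic potential of the particles converges to a Gaussian free field.

Our second result is quantitative and reaches mesoscopic scales. The \emph{static structure factor} is $S_n(l)=N^{-1}\Var X(Y)$, where $Y$ is any real spherical harmonic of degree $l$ with $\int Y^2d\sigma=1$.

\begin{theorem}\label{thm:sumrule}
Fix $m,k\geq1$. There exists $c>0$ such that
\[
S_n(l)=\frac{l(l+1)}{2Q}\big(1+O(n^{-c})\big)
\]
uniformly for $1\leq l\leq n^c$.
\end{theorem}

In terms of the wave number $\mathsf{q}=\sqrt{l(l+1)/Q}$, measured in inverse magnetic lengths, this reads $S\sim\mathsf{q}^2/2$. This is the perfect screening sum rule, which is the starting point of the theory of collective excitations in \cite{GMP86}.

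\begin{remark}
For $k=0$, the measure \eqref{eq:law} is the spherical full polyanalytic ensemble. The formula in Theorem \ref{thm:CLT} then becomes $m\|f\|^2_{H^1}$, which is the bulk term in \cite{HW19,JS26} and is known on the sphere \cite{Ko26}. For $m=1$, Theorem \ref{thm:CLT} is the spherical counterpart of \cite{LS18,BBNY19} at inverse temperature $2k+2$. The new cases are those with $m\geq2$.
\end{remark}

\begin{remark}
Multiplying \eqref{eq:law} by $e^{tX(f)}$ adds the magnetic flux $-t\nabla^2f\,d\sigma$, where $\nabla^2$ is the Laplace--Beltrami operator. The derivative of $\E X(g)$ at $t=0$ is the covariance of $X(f)$ and $X(g)$. By Theorem \ref{thm:CLT}, it tends to $-\nu\int g\nabla^2f\,d\sigma$. Thus, in linear response, each added flux quantum attracts $m/(km+1)$ particles. This is the St\v{r}eda form of the fractional quantization of the Hall conductance.
\end{remark}

We now describe the proof. As in \cite{LS18,BBNY19}, we deduce the central limit theorem from knowledge of the free energy of perturbed ensembles up to $o(N)$, together with a convexity argument. In those works, both steps use the pair interaction. Here we replace it by three ingredients.

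First, fusing $m$ particles at one point turns $\Psi_n$ into $\Psi_{n-1}$ times a power of the characteristic polynomial. Related recursions appear in \cite{CBYS19}. From this identity we obtain moment bounds for random Lagrange interpolation functions, which for Coulomb gases go back to Ameur \cite{Am18}.

Second, for radial weights we cut the sphere into annuli and show that the free energy is additive. The gluing inequality is an extension of the supermultiplicativity found by Jansen, Lieb and Seiler \cite{JLS09} for Laughlin's state. For that state, a reverse inequality on a cylinder of fixed radius is proved in \cite{Ja12}. We need one whose error is small compared with $N$ when the circumference is of order $\sqrt N$. Rearranging the annuli then shows that the free energy is almost affine along a suitable path of weights.

Third, we show that the free energy is almost convex along the same path. The excess convexity controls the distance between a linear statistic and a score function. For $m=1$, this is in the spirit of the convexity theorems of Berndtsson \cite{Bt09}. An almost affine function has little excess convexity, and Stein's identity completes the proof, as in \cite{LLW19}. Rotation invariance allows us to use radial perturbations only.

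\subsection{Further directions}

Our theorems concern the sphere, where there is no edge. For the planar Jain state, and for its analogue built from the $q$-deformed weight of \cite{JS26}, we expect the variance to be $\nu$ times the sum of the Dirichlet and $H^{1/2}$ terms of \cite{RV07}. We do not prove this. We also do not treat the projection of $\Psi_n$ onto the lowest Landau level.

\subsection*{Organization of the paper}

Section \ref{sec:apriori} introduces radial weights and proves the a priori estimates. Section \ref{sec:local} establishes the locality of the free energy, and Section \ref{sec:convex} its approximate convexity. Theorems \ref{thm:CLT} and \ref{thm:sumrule} are proved in Section \ref{sec:proof}.

\section{Radial weights and a priori estimates}\label{sec:apriori}

From now on, $n$ is large, and $c,C$ denote positive constants that depend only on $m$ and $k$. We write $z=e^{x/2+i\theta}$ and regard functions of $x$ as radial functions of $z$. The chordal distance is
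\[
d(z,w)=\frac{|z-w|}{\sqrt{(1+|z|^2)(1+|w|^2)}}\leq 1.
\]
We put $b=B+2=\kappa n+m-k$ and $b_1=n+m-2$.

\subsection{Admissible weights}

The round sphere corresponds to $\varphi_0(x)=\log(1+e^x)$. Its Legendre transform is $\varphi_0^*(s)=s\log s+(1-s)\log(1-s)$.

\begin{definition}
A function $\varphi(x)=\max_{0\leq s\leq1}(sx-\varphi^*(s))$ is \emph{admissible} if $\varphi^*=\varphi_0^*+F$, where $F$ vanishes on $[0,1/7]$, is affine on $[2/5,1]$ and satisfies $|F'|\leq1$, and if $(\varphi^*)''\geq1$ in the sense of distributions.
\end{definition}

An admissible $\varphi$ is $C^1$, with $0\leq\varphi''\leq1$. It equals $\varphi_0$ for $x\leq-C$, and it equals a bounded translate of $\varphi_0$ plus a bounded constant for $x\geq C$. Hence $\psi=\varphi-\varphi_0$ is bounded and Lipschitz on the sphere. All estimates below are uniform over admissible $\varphi$.

We set $U=b\varphi-x$ and
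\[
d\mathsf{m}=e^{-U}\frac{dx\,d\theta}{2\pi}=e^{-B\varphi-2\psi}d\sigma,\qquad Z=\int|\Psi_n|^2\,d\mathsf{m}^{\otimes N}.
\]
Until Section \ref{sec:proof}, $\mathbb{P}$ and $\E$ refer to $Z^{-1}|\Psi_n|^2\mathsf{m}^{\otimes N}$. For $\varphi=\varphi_0$ this is \eqref{eq:law}.

Enumerate the monomials $z^j\overline z^r\in\mathcal{P}_n$ as $e_0,\dots,e_{N-1}$, by increasing angular momentum $L_a=j-r$ and, for equal $L_a$, by increasing $r$. Put $d_a=j+r$ and $\tau_a=d_a+ka$. Then
\begin{equation}\label{eq:tau}
0<\frac{\tau_a+1}{b}<1,\qquad \frac{\tau_a+1}{b}=\frac aN+O(n^{-1}).
\end{equation}
The \emph{reduced free energy} is
\begin{equation}\label{eq:F}
\F(\varphi)=\log\frac{Z}{N!}-\sum_a\sup_x\big(\tau_ax-U(x)\big)=\log\frac Z{N!}-b\sum_a\varphi^*\Big(\frac{\tau_a+1}b\Big).
\end{equation}

For $0\leq j\leq d\leq Cn$, the form of $\varphi$ near the poles gives
\begin{equation}\label{eq:window}
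\sup_{x\in\mathbb{R}}(jx-d\varphi(x))\leq C+\sup_{|x|\leq\log n}(jx-d\varphi(x)).
\end{equation}
Consequently, for every $w\in\mathbb{C}\setminus\{0\}$ and every integer $0\leq d\leq Cn$, there is an integer $0\leq j\leq d$ such that
\begin{equation}\label{eq:peak}
|z|^{2j}e^{-d\varphi(z)}\leq n^C|w|^{2j}e^{-d\varphi(w)}\qquad\text{for all }z.
\end{equation}
Indeed, with $x_w=\log|w|^2$, take $j=\lfloor d\varphi'(x_w)\rfloor$ if $|x_w|\leq\log n$, and use convexity. Otherwise take $j=0$ or $j=d$, according to the sign of $x_w$.

\subsection{Estimates for polyanalytic functions}

A function $g$ is \emph{$m$-analytic} if $\dbar^mg=0$. We write $\D(w,\rho)$ for a disk and $\D_\rho=\D(0,\rho)$. In the next lemma, the constants also depend on the order of the derivatives.

\begin{lemma}\label{lem:poly}
(i) If $g$ is $m$-analytic in $\D(w,\rho)$, then
\[
\sup_{\D(w,\rho/2)}|\nabla^lg|\leq C\rho^{-l-1}\|g\|_{L^2(\D(w,\rho)\setminus\D(w,3\rho/4))}.
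\]
(ii) Let $\Theta\geq1$, and let $J=e^{q}\prod_j(z-w_j)$ have at most $\Theta$ linear factors, where $q$ is holomorphic and $|q'|\leq\Theta$ in $\D_3$. If $g$ is $m$-analytic in $\D_3$, then
\[
\|J\,\partial^l\dbar^{l'}g\|_{L^2(\D_1)}\leq C\Theta^l\|Jg\|_{L^2(\D_2)}.
\]
\end{lemma}

\begin{proof}
(i) Let $\varrho$ be a smooth cutoff in $\D(w,\rho)$ that equals $1$ on $\D(w,3\rho/4)$. Then $\varrho g$ is the convolution of $\dbar^m(\varrho g)$ with the fundamental solution $\overline z^{m-1}/((m-1)!z)$. Every term of $\dbar^m(\varrho g)$ contains a derivative of $\varrho$. Integrating by parts gives the claim.

(ii) Let $1\leq\rho<\rho'\leq2$. Applying (i) in a small disk about $w$ shows that
\[
\|f\|_{L^2(\D_\rho)}\leq C_{\rho,\rho'}\|(z-w)f\|_{L^2(\D_{\rho'})}
\]
for all $m$-analytic $f$, uniformly in $w\in\mathbb{C}$. The derivative $\partial^iJ$ is a sum over sets $I$ with $|I|\leq i$. Each term is $J/\prod_{j\in I}(z-w_j)$ times a holomorphic function bounded by $C\Theta^{i-|I|}$ on $\D_2$. There are at most $\Theta^t$ sets of size $t$. Hence $\|g\,\partial^iJ\|_{L^2(\D_{3/2})}\leq C\Theta^i\|Jg\|_{L^2(\D_2)}$. Now apply (i) to the $m$-analytic functions $g\,\partial^iJ$ in the identity
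\[
J\,\partial^l\dbar^{l'}g=\sum_{i=0}^l(-1)^i\binom li\partial^{l-i}\dbar^{l'}(g\,\partial^iJ).\qedhere
\]
\end{proof}

\subsection{Lagrange functions}

Put
\[
\widehat\Phi=|\Phi_n|\prod_ie^{-b_1\varphi(z_i)/2},\qquad \widehat\Delta=|\Delta|\prod_ie^{-(N-1)\varphi(z_i)/2}.
\]
Let $z^{i\to w}$ be the configuration $z$ with $z_i$ replaced by $w$, and define
\[
\Lambda=\max_i\sup_w\max\bigg\{\frac{\widehat\Phi(z^{i\to w})}{\widehat\Phi(z)},\frac{\widehat\Delta(z^{i\to w})}{\widehat\Delta(z)}\bigg\}\geq1.
\]

\begin{proposition}\label{prop:Lambda}
We have $\E\Lambda^2\leq n^C$.
\end{proposition}

\begin{proof}
For a configuration $\zeta$ of $N-m$ points, let $\chi_\zeta(w)=\prod_j(w-\zeta_j)$ and
\[
H_\zeta=\sup_w|\chi_\zeta(w)|^2e^{-(N-m)\varphi(w)},\qquad \mathcal{C}=\int H_\zeta^\kappa\,|\Psi_{n-1}(\zeta)|^2\,d\mathsf{m}^{\otimes(N-m)}.
\]
We show that $Z\,\E\Lambda^2\leq n^C\mathcal{C}$ and that $\mathcal{C}\leq n^CZ$.

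\emph{Step 1.} Let $w\neq0$ and $0\leq j<n$. The polynomials $z^j$ and $(z-w)z^i$, $0\leq i\leq n-2$, form a basis of the polynomials of degree less than $n$. The transition determinant is $\pm w^j$. Laplace expansion in the corresponding basis of $\mathcal{P}_n$ gives
\begin{equation}\label{eq:fusion}
w^{jm}\Phi_n(z)=\sum_{|I|=m}\pm\overline{\Delta(z_I)}\,\Big(\prod_{i\in I}z_i^j\Big)\chi_{z_{I^c}}(w)\,\Phi_{n-1}(z_{I^c}).
\end{equation}
For $j=0$, this also holds at $w=0$.

Apply \eqref{eq:fusion} to $z^{1\to w}$, with $j$ given by \eqref{eq:peak} for $d=n-1$. Only sets $I\ni1$ contribute. Note that $|\Delta(z_I)|^2\prod_{i\in I}e^{-(m-1)\varphi(z_i)}\leq C$ and $m(n-1)=N-m$. Writing $\zeta=z_{I^c}$, we obtain
\[
\sup_w\widehat\Phi(z^{1\to w})^2\leq n^C\sum_{I\ni1}H_\zeta\,|\Phi_{n-1}(\zeta)|^2\prod_je^{-b_1\varphi(\zeta_j)}.
\]
For each such $I$, factoring the Vandermonde determinant gives
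\[
\sup_w\widehat\Delta(z^{1\to w})^2\leq CH_\zeta^m\,|\Delta(\zeta)|^2\prod_je^{-(N-1)\varphi(\zeta_j)}.
\]
Multiply the first bound by the $k$-th power of the second, and integrate against $\prod_ie^{-2\psi(z_i)}d\sigma(z_i)$. This yields
\[
Z\,\E\bigg[\sup_w\frac{\widehat\Phi(z^{1\to w})^2}{\widehat\Phi(z)^2}\ \sup_w\frac{\widehat\Delta(z^{1\to w})^{2k}}{\widehat\Delta(z)^{2k}}\bigg]\leq n^C\mathcal{C}.
\]
Both suprema are at least $1$, and $k\geq1$. Summing over the particles gives $Z\,\E\Lambda^2\leq n^C\mathcal{C}$.

\emph{Step 2.} Let $W_n=|\Psi_n|^2\prod_i(1+|z_i|^2)^{-B}$, and define $W_{n-1}$ with the exponent $B-\kappa$ belonging to $n-1$. Both functions are rotation invariant. We claim that, for all $w$ and $\zeta$,
\begin{equation}\label{eq:cluster}
\int_{\{z:\,d(z,w)<1/n\}^m}W_n(z_1,\dots,z_m,\zeta)\,d\sigma^{\otimes m}\geq n^{-C}W_{n-1}(\zeta)\prod_jd(w,\zeta_j)^{2\kappa}.
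\end{equation}
We may assume $w=0$. Let $I=\{1,\dots,m\}$. By \eqref{eq:fusion} with $w=0$ and $j=0$, the part of $\Psi_n(z_I,\zeta)$ of lowest degree in the holomorphic variables $z_1,\dots,z_m$ is
\[
\pm\overline{\Delta(z_I)}\,\Delta(z_I)^k\,\chi_\zeta(0)^\kappa\,\Psi_{n-1}(\zeta).
\]
Hence the coefficient of $\prod_{i\leq m}z_i^{k(i-1)}\overline z_i^{i-1}$ is $\pm\chi_\zeta(0)^\kappa\Psi_{n-1}(\zeta)$. Applying Lemma \ref{lem:poly}(i) in each of the $m$ variables gives \eqref{eq:cluster}.

Now choose $w$ to attain $H_\zeta$. Since $\psi$ is bounded and Lipschitz, we have $\prod_{i\leq m}e^{-b\psi(z_i)}\geq c\,e^{-\kappa(N-m)\psi(w)}$ on the domain of integration. Multiplying \eqref{eq:cluster} by the weights $e^{-b\psi}$ and integrating over $\zeta$ gives $Z\geq n^{-C}\mathcal{C}$.
\end{proof}

We shall use the normalized Slater matrix
\[
\M_{ia}=\frac{e_a(z_i)\,e^{-b_1\varphi(z_i)/2}}{\sup_z|e_a(z)|\,e^{-b_1\varphi(z)/2}}.
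\]
Its entries satisfy
\begin{equation}\label{eq:entries}
|\M_{ia}|^2=\exp\big(-b_1[\varphi(x_i)+\varphi^*(s)-sx_i]\big)\leq1,\qquad s=\frac{d_a}{b_1}=\frac{L_a}{n}+O(n^{-1}).
\end{equation}

\begin{lemma}\label{lem:inverse}
We have $\|\M^{-1}\|\leq n^C\Lambda$. Moreover, the Lagrange function $g_i(w)=\Phi_n(z^{i\to w})/\Phi_n(z)=\sum_ac_{ia}e_a(w)$ satisfies $|c_{ia}e_a(z_i)|\leq n^C\Lambda|\M_{ia}|$.
\end{lemma}

\begin{proof}
Suppose that $g=\sum c_ae_a$ satisfies $|g|^2\leq e^{b_1\varphi}$ everywhere. Its component of angular momentum $L=L_a$ obeys the same bound, and has the form $z^Lq(|z|^2)$ with $\deg q<m$. By \eqref{eq:window}, the function $d_ax-b_1\varphi(x)$ comes within $C$ of its supremum at some point $x_*$. On $[x_*,x_*+1/n]$, the function $Lx-b_1\varphi(x)$ varies by at most $C$. Interpolating $q$ on the corresponding interval gives $|c_a|\sup|e_a|e^{-b_1\varphi/2}\leq n^C$.

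Apply this to $g=\Lambda^{-1}e^{b_1\varphi(z_i)/2}g_i$. The quantities just bounded are then the numbers $\Lambda^{-1}|(\M^{-1})_{ai}|$. Finally, $c_{ia}e_a(z_i)=\M_{ia}(\M^{-1})_{ai}$.
\end{proof}

\subsection{The logarithmic potential}

Let $\chi(w)=\prod_{i=1}^N(w-z_i)$ and
\[
h=\log|\chi|^2-N\varphi,\qquad h^*=\max_{\mathbb{S}^2}h,\qquad \overline h(x)=\sum_i\max(x,x_i)-N\varphi(x).
\]
Thus $\overline h$ is the mean of $h$ over circles.

\begin{lemma}\label{lem:potential}
For all $w$ and $x$, we have
\begin{align}
0\leq h^*-h(w)&\leq C\log(n\Lambda)-2\log\min_id(w,z_i),\label{eq:h}\\
0\leq h^*-\overline h(x)&\leq C(\log(n\Lambda)+|x|).\label{eq:hbar}
\end{align}
If $f(x)$ is bounded and $f'$ has bounded variation, then
\begin{equation}\label{eq:radial}
\Big|X(f)-N\int f\varphi''\,dx\Big|\leq C\log(n\Lambda)\int(1+|x|)\,|df'|.
\end{equation}
\end{lemma}

\begin{proof}
We have $\widehat\Delta(z^{i\to w})/\widehat\Delta(z)=c_ie^{(h(w)+\psi(w))/2}/d(w,z_i)$, with $c_i$ independent of $w$. At a maximum of $h$, this shows that $c_ie^{h^*/2}\leq C\Lambda$. Lagrange interpolation of the monomial in \eqref{eq:peak}, with $d=N-1$, gives
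\[
1\leq n^C\sum_i\frac{\widehat\Delta(z^{i\to w})}{\widehat\Delta(z)}\leq\frac{n^C\Lambda\,e^{(h(w)-h^*)/2}}{\min_id(w,z_i)}.
\]
This is \eqref{eq:h}. On the circle of parameter $x$, the angles with $\min_id(w,z_i)<t$ have measure at most $CNte^{|x|/2}$, and \eqref{eq:hbar} follows. Since $\overline h''=\sum_i\delta_{x_i}-N\varphi''$, the left-hand side of \eqref{eq:radial} equals $|\int(\overline h-h^*)\,df'|$.
\end{proof}

We shall vary the weight along paths $\varphi_t^*=\varphi^*+tF$. The maximizer in the definition of $\varphi_t(x)$ is unique and equals $\varphi_t'(x)$. Hence
\begin{equation}\label{eq:firstvar}
\partial_t\varphi_t=-f_t,\qquad \frac{d}{dt}\F(\varphi_t)=b\Big[\E X(f_t)-\sum_aF\Big(\frac{\tau_a+1}b\Big)\Big],\qquad f_t:=F\circ\varphi_t'.
\end{equation}
We have $\int f_t\varphi_t''\,dx=\int_0^1F\,ds$, and $\E\log(n\Lambda)\leq C\log n$ by Proposition \ref{prop:Lambda}. Therefore \eqref{eq:tau} and \eqref{eq:radial} give the following bound.

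\begin{lemma}\label{lem:Lipschitz}
If $\varphi_t$ is admissible for $0\leq t\leq1$, then
\[
|\F(\varphi_1)-\F(\varphi)|\leq Cn\log n\,\Big(\sup|F'|+\sup_t\int(1+|x|)\,|df_t'|\Big).
\]
\end{lemma}

\section{Locality of the free energy}\label{sec:local}

\subsection{Decomposition into blocks}

Put
\[
\eps=n^{-1/40},\qquad D=\eps^6,\qquad \Gamma_p=\lfloor n/6\rfloor+(p-1)\lfloor\eps^2n\rfloor\quad(1\leq p\leq K),
\]
where $K\asymp\eps^{-2}$ is the largest index with $\Gamma_K\leq n/3$. Let $\Gamma_0=-\infty$ and $\Gamma_{K+1}=\infty$. For $0\leq p\leq K$, \emph{block $p$} consists of the monomials $e_a$ with $\Gamma_p\leq L_a<\Gamma_{p+1}$. Let $N_p$ be their number, and let $N_{<p}=N_0+\dots+N_{p-1}$. For $1\leq p\leq K$, we have $N_{<p}=m\Gamma_p+\binom m2$, and we define
\[
\beta_p=\Gamma_p+kN_{<p},\qquad s_p=\frac{\beta_p+1}{b}=\frac{\Gamma_p}n+O(n^{-1}).
\]
The points $s_p$ are equally spaced, with step $\lambda\asymp\eps^2$.

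Let $G_0=(\varphi_0^*)''=1/(s(1-s))$. A \emph{profile} is a function $G$ that equals $G_0$ outside $[s_1,s_K]$, such that $|G-G_0|\leq1$ and $G-G_0$ has total variation at most $C$. It determines an admissible weight through $(\varphi^*)''=G$. We write $\F(G)$ for the corresponding reduced free energy. The \emph{pieces} of $G$ are the functions $G^{(p)}(s)=G(s_p+s)$ on $[0,\lambda]$, for $1\leq p<K$.

\begin{proposition}\label{prop:local}
There are a number $\F_{\rm cap}$ and a functional $\F_{\rm bl}$, depending only on $m,k,n$, such that every profile satisfies
\[
\F(G)=\F_{\rm cap}+\sum_{p=1}^{K-1}\F_{\rm bl}(G^{(p)})+O(\eps^2n\log n).
\]
\end{proposition}

To prove this, we first open gaps between the blocks by adding $F=D\sum_p(s-s_p)_+$ to $\varphi^*$. Along this path, $f_t'=F'(\varphi_t')\varphi_t''$. Here $F'$ is monotone and bounded by $KD$, and $\int(1+|x|)|d\varphi_t''|\leq CK$. By Lemma \ref{lem:Lipschitz}, the free energy changes by
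\begin{equation}\label{eq:gapcost}
O(K^2Dn\log n)=O(\eps^2n\log n).
\end{equation}

Until the end of the proof of Proposition \ref{prop:local}, $\varphi$ denotes the new weight. It is affine with slope $s_p$ on an interval $[y_p-D/2,y_p+D/2]$, where $U'=\beta_p$. Outside these \emph{gaps}, $\varphi''$ is bounded below on bounded sets. We call the points $y_p$ \emph{walls}, and set $y_0=-\infty$ and $y_{K+1}=\infty$. We also put
\[
\delta_p(x)=\varphi(x)-\varphi(y_p)-s_p(x-y_p)\geq0.
\]
Let $\Phi_{(p)}$ be the Slater determinant of block $p$, a function of $N_p$ variables. Define
\[
\Psi_{(p)}=\Phi_{(p)}\Delta^k\prod_iz_i^{kN_{<p}},\qquad Z_{(p)}=\int_{\{y_p<x<y_{p+1}\}^{N_p}}|\Psi_{(p)}|^2\,d\mathsf{m}^{\otimes N_p}.
\]

\begin{lemma}\label{lem:cut}
We have
\[
0\leq\log\frac Z{N!}-\sum_{p=0}^K\log\frac{Z_{(p)}}{N_p!}\leq n^{4/5}.
\]
\end{lemma}

\subsection{Gluing and cutting}

\begin{proof}[Proof of the lower bound in Lemma \ref{lem:cut}]
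Restrict the integral $Z$ to configurations with $N_p$ particles in the $p$-th annulus. These can be labeled in $N!/\prod_pN_p!$ ways. Rotate the particles of the $p$-th annulus by an angle $\theta_p$, which preserves the measure. Then $\Psi_n$ becomes a trigonometric polynomial in $\theta_0,\dots,\theta_K$.

In the Laplace expansion of each of the $k+1$ determinants in $\Psi_n$, there is a unique term that minimizes the frequencies of $\theta_0,\theta_1,\dots$ in lexicographic order. It assigns the monomials to the annuli in order of angular momentum. Hence the corresponding Fourier coefficient of $\Psi_n$ is $\pm\prod_p\Psi_{(p)}$. Bessel's inequality gives $Z/N!\geq\prod_pZ_{(p)}/N_p!$.
\end{proof}

\begin{proof}[Proof of the upper bound in Lemma \ref{lem:cut}]
By Proposition \ref{prop:Lambda}, the event $\Omega=\{\Lambda\leq n^{C_1}\}$ has probability at least $1/2$ for a suitable $C_1$. In Steps 1--3 we fix a configuration in $\Omega$. Put
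\[
M=KD^{-1}\log^3n,\qquad T=D^{-1}M\log n.
\]

\emph{Step 1: the Slater determinant.} Suppose that $e_a$ belongs to a block on one side of the wall $y_p$, and that $x_i$ lies on the other side. We claim that
\begin{equation}\label{eq:offblock}
|\M_{ia}|^2\leq C\exp\Big(-\frac D2|L_a-\Gamma_p|-\frac n3\delta_p(x_i)\Big).
\end{equation}
If $L_a<\Gamma_p$ and $x_i>y_p$, bound the supremum in the definition of $\M_{ia}$ from below by the value at $x'=y_p-D/2$. This gives
\[
\log|\M_{ia}|^2\leq(d_a-b_1s_p)(x_i-x')-b_1\delta_p(x_i).
\]
Now $d_a-b_1s_p=L_a-\Gamma_p+O(1)$, and $\delta_p(x)\geq c|x-y_p|$ for $|x-y_p|\geq1$. This proves \eqref{eq:offblock}. The other case is symmetric.

Let $C_2$ be a large constant. Say that particle $i$ is \emph{near} block $p$ if $x_i\notin[y_p,y_{p+1}]$ and $n\delta_{p'}(x_i)\leq C_2\log n$, where $y_{p'}$ is the endpoint closest to $x_i$. In that case $|x_i-y_{p'}|\leq D$, because $nD^2=n^{7/10}$.

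Write $\M=\M_0+\M_1+\M_2$. The matrix $\M_0$ contains the entries for which the particle lies in the annulus of the block of $e_a$. The matrix $\M_1$ contains those for which it is near that block. By \eqref{eq:offblock}, the entries of $\M_2$ are $O(n^{-C_2/6})$. The same holds for the entries of $\M_1$, except in at most $CKD^{-1}\log n$ columns. Consider the polynomial
\[
q(t)=\frac{\det(\M_0+t\M_1)}{\det\M}=\det\big(1+\M^{-1}((t-1)\M_1-\M_2)\big).
\]
By Lemma \ref{lem:inverse}, if $C_2$ is large enough, then $|q(1)|\geq1/2$. Moreover, for $|t|=2$, all but $CKD^{-1}\log n$ singular values of $\M^{-1}((t-1)\M_1-\M_2)$ are at most $n^{-2}$, and the others are at most $n^C$. Hence $|q(t)|\leq\exp(CKD^{-1}\log^2n)$ on this circle. By Cauchy's estimate, the coefficients of $q$ of degree at most $M$ have a sum of modulus at least $1/4$.

Expand $\det(\M_0+t\M_1)$ along the blocks of columns. The terms correspond to partitions $(I_p)$ of the particles with $|I_p|=N_p$, in which every particle is in the annulus of its block or near its block. The exponent of $t$ counts the particles of the second kind, which we call \emph{misplaced}. At most $n^{CM}$ partitions have at most $M$ misplaced particles. Hence one of them satisfies
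\begin{equation}\label{eq:slatercut}
|\Phi_n(z)|\leq n^{CM}\prod_p|\Phi_{(p)}(z_{I_p})|.
\end{equation}
We fix this partition and write $\pi(i)=p$ for $i\in I_p$.

\emph{Step 2: the potential near a wall.} In the $p$-th gap, $\overline h$ is convex, with derivative $\#\{i:x_i<x\}-Ns_p$. By \eqref{eq:hbar}, its oscillation there is at most $C\log n$. Therefore
\begin{equation}\label{eq:count}
|\#\{i:x_i<x\}-Ns_p|\leq CD^{-1}\log n\qquad\text{for }|x-y_p|\leq D/3.
\end{equation}
Call a particle \emph{exceptional} if it is misplaced or if $x_i$ is within $D/4$ of a wall. Call it \emph{regular} otherwise. By \eqref{eq:count}, there are at most $2M$ exceptional particles, and they satisfy $|x_i|\leq C$. With sums over regular particles only, define
\[
P_p^-(w)=\sum_{x_i<y_p}\log\Big|1-\frac{z_i}w\Big|,\qquad P_p^+(w)=\sum_{x_i>y_p}\log\Big|1-\frac w{z_i}\Big|.
\]
The function $P=P_p^-+P_p^+$ is subharmonic in $\mathbb{C}\setminus\{0\}$. Its mean vanishes on every circle with $|x-y_p|\leq D/4$. Let $N'$ be the number of terms in $P_p^-$, so that $N'=Ns_p+O(M)$ by \eqref{eq:count}. Then
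\[
2P(w)=h(w)+N\varphi(x)-N'x-\sum_{i\text{ exceptional}}\log|w-z_i|^2+\text{const}.
\]
We evaluate the constant by averaging over the circle $x=y_p$ and using \eqref{eq:hbar}. We then bound $P(w)$ by its mean over $\partial\D(w,1/n)$. On that circle $h\leq h^*$, and each $\log|\cdot-z_i|$ has mean at least $-\log n$. This gives
\begin{equation}\label{eq:P}
2P(w)\leq CM\log n+N\delta_p(x)\qquad\text{for }|x-y_p|\leq1.
\end{equation}
In particular, $P$ has $L^1$ norm at most $CM\log n$ on the two circles $x=y_p\pm D/4$.

For $l\geq1$, introduce the power sums of the regular particles,
\[
c^-_{p,l}=\sum_{x_i<y_p}(z_ie^{-y_p/2})^l,\qquad c^+_{p,l}=\sum_{x_i>y_p}(z_ie^{-y_p/2})^{-l}.
\]
The $l$-th Fourier coefficients of $P$ on the two circles are
\[
-\frac1{2l}\Big(c^+_{p,l}\,e^{\pm lD/8}+\overline{c^-_{p,l}}\,e^{\mp lD/8}\Big).
\]
Solving for $c^\pm_{p,l}$, we find
\begin{equation}\label{eq:modes}
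|c^\pm_{p,l}|\leq\frac{ClM\log n}{\sinh(lD/8)}\leq CTe^{-lD/16}.
\end{equation}

\emph{Step 3: the Vandermonde determinant.} We have
\[
|\Delta(z)|=e^{\mathcal{X}}\prod_p\Big(|\Delta(z_{I_p})|\prod_{i\in I_p}|z_i|^{N_{<p}}\Big),\qquad \mathcal{X}=\sum_{\pi(i)<\pi(j)}\log\Big|1-\frac{z_i}{z_j}\Big|.
\]
Pairs of exceptional particles contribute at most $CM^2$ to $\mathcal{X}$. With $c^+_{K+1,l}=0$, pairs of regular particles contribute
\[
-\re\sum_{p=1}^K\sum_{l\geq1}\frac{c^-_{p,l}}l\big(c^+_{p,l}-e^{-l(y_{p+1}-y_p)/2}c^+_{p+1,l}\big)\leq CKT^2\log n.
\]
An exceptional particle $i\in I_p$, paired with all regular particles, contributes $P_p^-(z_i)+P_{p+1}^+(z_i)$, where $P_0^-=P_{K+1}^+=0$.

By \eqref{eq:modes}, we have $|P_p^-|\leq CT\log n$ for $x\geq y_p$, and $|P_p^+|\leq CT\log n$ for $x\leq y_p$. If $x_i<y_p$, then particle $i$ is near block $p$, so that $N\delta_p(x_i)\leq C\log n$. In this case \eqref{eq:P} gives
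\[
P_p^-(z_i)=P(z_i)-P_p^+(z_i)\leq CT\log n.
\]
The term $P_{p+1}^+(z_i)$ is bounded in the same way. Altogether,
\[
\mathcal{X}\leq CKT^2\log n\leq Cn^{3/4}\log^9n.
\]
Together with \eqref{eq:slatercut}, this shows that
\begin{equation}\label{eq:pointcut}
|\Psi_n(z)|^2\leq\exp(Cn^{3/4}\log^9n)\prod_p|\Psi_{(p)}(z_{I_p})|^2.
\end{equation}

\emph{Step 4: integration.} It remains to move the misplaced particles back into their annuli. As a function of one variable, $\Psi_{(p)}$ has the form $g=\sum_Lz^Lq_L(|z|^2)$ with $\deg q_L<m$. Here $L\leq\beta_{p+1}$ if $p<K$, and $L\geq\beta_p$ if $p>0$.

Let $y=y_{p+1}$. For $x\geq y-D/2$ we have $U'\geq\beta_{p+1}$, so $Lx-U(x)$ is nonincreasing there. Orthogonality in $\theta$, and the equivalence of norms on polynomials of degree less than $m$, give
\[
\int_{y<x<y+D}|g|^2\,d\mathsf{m}\leq C\int_{y-D/2<x<y}|g|^2\,d\mathsf{m}.
\]
The analogous inequality holds at the wall $y_p$.

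We now integrate \eqref{eq:pointcut} over $\Omega$. We sum over the $N!/\prod_pN_p!$ partitions and over the at most $n^{CM}$ choices of misplaced particles and their walls. Each misplaced particle is moved back at the cost of a factor $C$. We obtain
\[
\frac Z2\leq\exp(Cn^{3/4}\log^9n)\,N!\prod_p\frac{Z_{(p)}}{N_p!}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Define
\[
\F_p=\log\frac{Z_{(p)}}{N_p!}-\sum_{e_a\in\text{block }p}\ \sup_{y_p<x<y_{p+1}}(\tau_ax-U(x)).
\]
For $e_a$ in block $p$, we have $\beta_p\leq\tau_a\leq\beta_{p+1}+2m$, where the inequality involving $\beta_0$ or $\beta_{K+1}$ is omitted. Thus restricting the supremum to the annulus affects only $O(1)$ terms per block, each by $O(1)$. By \eqref{eq:gapcost} and Lemma \ref{lem:cut},
\[
\F(G)=\sum_{p=0}^K\F_p+O(\eps^2n\log n).
\]
The function $\Psi_{(p)}$ is homogeneous under real dilations, and its degree is the sum of the $\tau_a$ over the block. Hence $\F_p$ is unchanged if the annulus and $U$ are translated together in $x$, or if a constant is added to $U$.

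For $1\leq p<K$, the function $\Psi_{(p)}\prod_iz_i^{-\beta_p}$ and the numbers $\tau_a-\beta_p$ do not depend on $p$. On $[y_p,y_{p+1}]$, the function $U-\beta_px=b(\varphi-s_px)$ is determined by $G^{(p)}$, up to a translation and an additive constant. Therefore $\F_p=\F_{\rm bl}(G^{(p)})$ for a functional $\F_{\rm bl}$ independent of $p$. For the same reason, $\F_0$ and $\F_K$ do not depend on $G$.
\end{proof}

\subsection{Rearranging the blocks}

Let $r_0\geq5$ be an integer depending only on $m$ and $k$, to be fixed in Section \ref{sec:convex}. Let $F$ be a smooth real function with
\begin{equation}\label{eq:Fclass}
\operatorname{supp}F\subset[1/5,3/10],\qquad\|F\|_{C^{r_0}}\leq1.
\end{equation}
For $|t|\leq\eps$, define $\varphi_t$ by $\varphi_t^*=\varphi_0^*+tF$, and write $\F(t)=\F(\varphi_t)$.

\begin{proposition}\label{prop:affine}
We have $|\F(\eps)+\F(-\eps)-2\F(0)|\leq C\eps^2n\log n$.
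\end{proposition}

\begin{proof}
The profiles $G_\pm=G_0\pm\eps F''$ have derivatives between $-C$ and $-c$ on $[s_1,s_K]$, and they agree with $G_0$ near the endpoints. Their inverse functions on this interval satisfy
\[
G_+^{-1}+G_-^{-1}=2G_0^{-1}+O(\eps^2).
\]
Label each of the $2K-2$ pieces of $G_+$ and $G_-$ by its value at the left endpoint. For $y\in[G_0(s_K),G_0(s_1)]$, the number of labels that are at least $y$ is therefore
\[
\frac2\lambda\big(G_0^{-1}(y)-s_1\big)+O(1).
\]
Sort the pieces by decreasing label. The pieces of ranks $2p-1$ and $2p$ then have labels $G_0(s_p)+O(\eps^2)$.

Concatenate the pieces of odd rank to form $\widetilde G_1$, and those of even rank to form $\widetilde G_2$. Then $|\widetilde G_i-G_0|\leq C\eps^2$. Each $\widetilde G_i$ has at most $K$ jumps, of size $O(\eps^2)$, so it is a profile. By Proposition \ref{prop:local},
\[
\F(G_+)+\F(G_-)=\F(\widetilde G_1)+\F(\widetilde G_2)+O(\eps^2n\log n).
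\]
Finally, apply Lemma \ref{lem:Lipschitz} to the linear path from $G_0$ to $\widetilde G_i$. The increment $\widetilde F$ of $\varphi^*$ has $\widetilde F''=\widetilde G_i-G_0$. Thus the supremum and the total variation of $\widetilde F'$ are $O(\eps^2)$, while $\int(1+|x|)|d\varphi''|\leq C$ along the path. Hence $\F(\widetilde G_i)=\F(G_0)+O(\eps^2n\log n)$.
\end{proof}

\section{Approximate convexity of the free energy}\label{sec:convex}

In this section, $\varphi=\varphi_t$ with $|t|\leq\eps$. Norms and inner products are taken in $L^2(\mathsf{m}^{\otimes N})$, and $\Psi=Z^{-1/2}\Psi_n$. We fix a compact interval $\mathcal{W}$ that contains $\{x:1/5\leq\varphi_t'(x)\leq3/10\}$ for all such $t$. We put
\[
\vartheta=z\partial=\partial_x-\frac i2\partial_\theta,\qquad\overline\vartheta=\overline z\,\dbar=\partial_x+\frac i2\partial_\theta,\qquad\mathsf{L}=\vartheta-\overline\vartheta.
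\]

\subsection{The lowering operator}

For a real function $u(x)$ supported in $\mathcal{W}$, define
\[
A_u=\sum_{i=1}^Nu(x_i)\,\overline\vartheta_i.
\]
This operator lowers the Landau level, and it commutes with multiplication by $\Delta^k$. For $m=1$ it annihilates $\Psi$. We shall show that, in general, $\Psi$ is an approximate eigenvector. We first bound the derivatives of the Lagrange function $g_1$ of Lemma \ref{lem:inverse}.

\begin{lemma}\label{lem:derivative}
Fix $l\geq0$, and let $Y_l=[(\mathsf{L}-\mu)^l\,\overline\vartheta g_1](z_1)$, where $\mu=n\varphi'(x_1)$ is treated as a constant. Then
\[
\E\big[|Y_l|^2;\,x_1\in\mathcal{W}\big]\leq C_l\,n^{l+1}\log^{2l}n.
\]
\end{lemma}

\begin{proof}
Condition on $z'=(z_2,\dots,z_N)$. Put $g(z)=\Phi_n(z,z')$ and $\chi_1(z)=\prod_{j\geq2}(z-z_j)$. The conditional law of $z_1$ is proportional to $|g\chi_1^k|^2d\mathsf{m}$.

Cover $\{x\in\mathcal{W}\}$ by disks $\D(z_0,\rho)$ with $\rho=n^{-1/2}$, so that the doubled disks have bounded overlap. For one such disk, let $x_0=\log|z_0|^2$ and
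\[
\mu_0=\lfloor n\varphi'(x_0)\rfloor,\quad\mu_1=\lfloor N\varphi'(x_0)\rfloor,\quad\widetilde g=z^{-\mu_0}g,\quad J=(z^{-\mu_1}\chi_1)^k.
\]
On $\D(z_0,12\rho)$, the functions $N\varphi-\mu_1x$ and $U-(\mu_0+k\mu_1)x$ vary by at most $C$. Also $|\mu-\mu_0|\leq C\sqrt n$ there.

Suppose that $J$ satisfies the hypothesis of Lemma \ref{lem:poly}(ii) after $\D(z_0,\rho)$ is rescaled to $\D_1$. Applying that lemma to $\widetilde g$ gives
\begin{equation}\label{eq:localBernstein}
\int_{\D(z_0,\rho)}|\chi_1^k(\mathsf{L}-\mu)^l\overline\vartheta g|^2\,d\mathsf{m}\leq C_l\,n^{l+1}\Theta^{2l}\int_{\D(z_0,2\rho)}|\chi_1^kg|^2\,d\mathsf{m}.
\end{equation}
The hypothesis always holds with $\Theta=CN$: take as linear factors the zeros in $\D(z_0,4\rho)$.

Call $z'$ \emph{good} if $\Lambda\leq n^{C_3}$ for some value of $z_1$. By Proposition \ref{prop:Lambda}, we can choose $C_3$, depending on $l$, so that $z'$ is good with probability at least $1-N^{-2l}$. Suppose that $z'$ is good, and use that value of $z_1$. There is a point $w\in\D(z_0,\rho)$ at distance at least $n^{-2}$ from all particles. By \eqref{eq:h}, the maximum of $|z^{-\mu_1}\chi|$ over $\D(z_0,12\rho)$ is at most $n^{C_l}$ times its value at $w$. By the maximum principle, the same holds for $|J|$ on $\D(z_0,10\rho)$.

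By Jensen's formula, $J$ has at most $C_l\log n$ zeros in $\D(z_0,4\rho)$. Dividing them out and applying the Borel--Carath\'eodory inequality shows that the hypothesis holds with $\Theta=C_l\log n$. Summing \eqref{eq:localBernstein} over the disks and averaging over $z'$ completes the proof.
\end{proof}

Let $x(s)=(\varphi^*)'(s)$. Define
\[
v_0(s)=(u+u')(x(s)),\qquad v_1(s)=-u'(x(s))e^{x(s)},\qquad c_u=\binom m2\sum_{L\in\mathbb{Z}}v_0(L/n),
\]
where $v_0=v_1=0$ outside $(0,1)$. Thus $v_0(s)+v_1(s)e^{-x}$ agrees with $u(x)$ to first order at $x=x(s)$.

\begin{proposition}\label{prop:lowering}
There is an integer $l_0$, depending only on $m$ and $k$, with the following property. If $r_0\geq l_0+5$ and $\|u\|_{C^{l_0+1}}\leq C$, then
\[
\|(A_u-c_u)\Psi\|^2\leq Cn\log^Cn.
\]
In particular, $|\langle A_u\Psi,\Psi\rangle|\leq Cn$.
\end{proposition}

\begin{proof}
Define an operator $\widetilde A$ on monomials $e_a=z^j\overline z^r$ by
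\[
\widetilde Ae_a=\big(v_0(L_a/n)+v_1(L_a/n)e^{-x}\big)\overline\vartheta e_a=r\,v_0(L_a/n)\,z^j\overline z^r+r\,v_1(L_a/n)\,z^{j-1}\overline z^{r-1}.
\]
The coefficients vanish unless $cn\leq L_a\leq(1-c)n$. Hence $\widetilde A$ maps $\mathcal{P}_n$ into itself, and its trace is $c_u$. Since $\Phi_n$ spans the top exterior power of $\mathcal{P}_n$, we have $\sum_i\widetilde A_i\Phi_n=c_u\Phi_n$. Therefore
\begin{equation}\label{eq:trace}
\frac{(A_u-c_u)\Psi}{\Psi}=\sum_{i=1}^N\sum_aR(x_i,L_a/n)\,c_{ia}\,\overline\vartheta e_a(z_i),
\end{equation}
where $R(x,s)=u(x)-v_0(s)-v_1(s)e^{-x}$ and the $c_{ia}$ are as in Lemma \ref{lem:inverse}.

Both $R$ and $\partial_sR$ vanish at $s=\varphi'(x)$. For $x$ within distance $1$ of $\mathcal{W}$, Taylor's formula gives
\[
R(x,s)=\sum_{l=2}^{l_0-1}R_l(x)(s-\varphi'(x))^l+O(|s-\varphi'(x)|^{l_0}),
\]
where the $R_l$ are bounded and supported in $\mathcal{W}$. Since $\varphi''\leq1$, formula \eqref{eq:entries} gives
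\[
|\M_{ia}|\leq C\exp\big(-cn(L_a/n-\varphi'(x_i))^2\big).
\]
By Lemma \ref{lem:inverse}, the Taylor remainders contribute at most $C_{l_0}n^{C-l_0/2}\Lambda$ to \eqref{eq:trace}, with an exponent $C$ independent of $l_0$.

If $x_i$ is farther from $\mathcal{W}$, then $R(x_i,L_a/n)=0$ unless $x(L_a/n)\in\mathcal{W}$. In that case $|R|\leq Ce^{|x_i|}$, while $|\M_{ia}|\leq e^{-cn(1+|x_i|)}$ by \eqref{eq:entries}. These terms contribute at most $e^{-cn}\Lambda$. By Proposition \ref{prop:Lambda}, we can fix $l_0$ so that both contributions are bounded in $L^2(\mathbb{P})$.

The remaining terms of \eqref{eq:trace} with $i=1$ are $n^{-l}R_l(x_1)Y_l$ for $2\leq l<l_0$. By Lemma \ref{lem:derivative}, their $L^2(\mathbb{P})$ norms are at most $Cn^{-1/2}\log^Cn$. Summing over the $N$ particles proves the first assertion. The second follows because $|c_u|\leq Cn$.
\end{proof}

We now fix $r_0=l_0+5$ in \eqref{eq:Fclass}.

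\subsection{The second derivative of the free energy}

Let $f=F\circ\varphi_t'$ and $u=F'\circ\varphi_t'$, so that $f'=u\varphi_t''$. By \eqref{eq:firstvar}, we have $\partial_tf=-u^2\varphi_t''$. With $A=A_u$, define
\[
\xi=b\big(X(f)-\E X(f)\big)\Psi,\qquad\eta=(A^*-A)\Psi,\qquad\mathcal{V}=\E X(u^2U'').
\]
Differentiating \eqref{eq:firstvar} gives
\begin{equation}\label{eq:secondvar}
\F''(t)=\|\xi\|^2-\mathcal{V}.
\end{equation}
The formal adjoint of $\overline\vartheta$ is $U'-\vartheta$. Hence
\begin{equation}\label{eq:score}
\re\frac\eta\Psi=-\sum_i\Big(u(x_i)\,\partial_{x_i}\log\big(|\Psi|^2e^{-U(x_i)}\big)+u'(x_i)\Big).
\end{equation}
This is minus the divergence, with respect to $\mathbb{P}$, of the vector field $\sum_iu(x_i)\partial_{x_i}$.

\begin{proposition}\label{prop:key}
At $t=0$, we have $\|\xi-\eta\|^2\leq Cn^{2-1/100}$.
\end{proposition}

\begin{proof}
\emph{Step 1: a lower bound for $\F''$.} Let $\alpha=(A-c_u)\Psi$. By Proposition \ref{prop:lowering}, $\|\alpha\|^2\leq Cn\log^Cn$. Integration by parts in \eqref{eq:score} gives
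\[
\re\langle\xi,\eta\rangle=b\,\E X(uf')=\mathcal{V}.
\]
A direct computation of the commutator gives
\[
AA^*-A^*A=X(u^2U''+u'^2)+A_{uu'}+A_{uu'}^*.
\]
By Proposition \ref{prop:lowering}, its expectation in the state $\Psi$ is $\mathcal{V}+O(n)$. Since $c_u$ is real and $(A-c_u)^*\Psi=\eta+\alpha$, it follows that
\[
\|\eta+\alpha\|^2=\|\alpha\|^2+\mathcal{V}+O(n),
\]
that is, $\|\eta\|^2=\mathcal{V}-2\re\langle\eta,\alpha\rangle+O(n)$. Combining these identities with \eqref{eq:secondvar}, we obtain
\[
\F''=\|\xi-\eta\|^2+2\re\langle\eta,\alpha\rangle+O(n).
\]
Write $\eta=\xi-(\xi-\eta)$, and use $2|\langle\xi-\eta,\alpha\rangle|\leq\frac12\|\xi-\eta\|^2+2\|\alpha\|^2$. This gives
\begin{equation}\label{eq:CR}
\F''\geq\frac12\|\xi-\eta\|^2+2\re\langle\xi,\alpha\rangle-Cn\log^Cn.
\end{equation}

\emph{Step 2: the middle term is almost a derivative.} Let $\omega(t)=\re\langle\alpha,\Psi\rangle$, so that $|\omega|\leq C\sqrt n\log^Cn$. Differentiating the measure, the operator and the constant in turn gives
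\[
\omega'=\re\langle\xi,\alpha\rangle+\re\langle A_{\partial_tu}\Psi,\Psi\rangle-\partial_tc_u=\re\langle\xi,\alpha\rangle+O(n).
\]
Here we used Proposition \ref{prop:lowering} and the explicit formula for $c_u$. By \eqref{eq:CR}, the function
\[
\mathcal{G}(t)=\F'(t)-2\omega(t)+Ctn\log^Cn
\]
is nondecreasing on $[-\eps,\eps]$ for a suitable $C$.

\emph{Step 3: from $t=\pm\eps$ to $t=0$.} Let $t_0=\sqrt\eps/n$. By monotonicity and Proposition \ref{prop:affine},
\[
\frac\eps2\big(\mathcal{G}(t_0)-\mathcal{G}(-t_0)\big)\leq\int_0^\eps\big(\mathcal{G}(t)-\mathcal{G}(-t)\big)\,dt\leq C\eps^2n\log^Cn.
\]
Hence $\F'(t_0)-\F'(-t_0)\leq C\eps n\log^Cn$.

Differentiating \eqref{eq:secondvar} once more, we see that $\F'''$ is $b^3$ times the third cumulant of $X(f)$, plus $b^2$ times covariances of smooth radial statistics, plus $O(n^2)$. By \eqref{eq:radial} and Proposition \ref{prop:Lambda},
\[
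|\F'''|\leq Cn^3\log^3n,\qquad\|\xi\|\leq Cn\log n.
\]
It follows that
\[
\F''(0)\leq\frac{C\eps n\log^Cn}{t_0}+Ct_0n^3\log^3n\leq C\sqrt\eps\,n^2\log^Cn.
\]
Insert this into \eqref{eq:CR} at $t=0$, and use $|\langle\xi,\alpha\rangle|\leq Cn^{3/2}\log^Cn$. Since $\sqrt\eps=n^{-1/80}$, the proposition follows.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

We return to the round sphere, $\varphi=\varphi_0$. Let $W$ be the density of $\mathbb{P}_n$ with respect to $\sigma^{\otimes N}$. For a smooth real function $f$ on $\mathbb{S}^2$, define the \emph{score}
\[
\mathcal{S}(f)=-\frac1b\sum_{i=1}^N\big(\nabla f(z_i)\cdot\nabla_i\log W+\nabla^2f(z_i)\big),
\]
and put $\mathcal{D}(f)=\fluct_n(f)-\mathcal{S}(f)$. Since $W$ is smooth and nonnegative on a compact manifold, $|\nabla W|^2/W$ is bounded. Hence $\mathcal{S}(f)\in L^2(\mathbb{P}_n)$. Integration by parts gives Stein's identity: for smooth $H$,
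\begin{equation}\label{eq:Stein}
\E[\mathcal{S}(f)H]=\frac1b\,\E\sum_i\nabla f(z_i)\cdot\nabla_iH.
\end{equation}

The map $f\mapsto\mathcal{D}(f)$ is linear and commutes with rotations. By Schur's lemma, there are numbers $\gamma_l\geq0$ such that
\[
\E\,\mathcal{D}(f)^2=\sum_{l\geq1}\gamma_l\|f_l\|_{L^2(\sigma)}^2,
\]
where $f_l$ is the component of $f$ in the harmonics of degree $l$. In the same way,
\[
\Var X(f)=N\sum_{l\geq1}S_n(l)\|f_l\|^2_{L^2(\sigma)}.
\]

\begin{lemma}\label{lem:gamma}
For all $l\geq1$, we have $\gamma_l\leq Cn^{-1/100}l^C$.
\end{lemma}

\begin{proof}
The round metric is $\varphi_0''\,(dx^2+4\,d\theta^2)$. Hence the gradient of $f=F\circ\varphi_0'$ is $u\,\partial_x$, with $u=F'\circ\varphi_0'$. By \eqref{eq:score}, we have $b\,\mathcal{D}(f)=\re((\xi-\eta)/\Psi)$. Proposition \ref{prop:key} and homogeneity give
\[
\E\,\mathcal{D}(f)^2\leq Cn^{-1/100}\|F\|_{C^{r_0}}^2
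\]
for every smooth $F$ supported in $[1/5,3/10]$.

The variable $s=\varphi_0'(x)$ is uniformly distributed under $\sigma$. The normalized zonal harmonic of degree $l$ is $Y(s)=\sqrt{2l+1}\,P_l(1-2s)$, where $P_l$ is the Legendre polynomial. Take $F=\varrho Y$, with a fixed nonzero bump function $\varrho\geq0$ supported in $[1/5,3/10]$. Markov's inequality for polynomials gives $\|F\|_{C^{r_0}}\leq Cl^C$. Laplace's asymptotic formula for $P_l$ gives
\[
\|f_l\|_{L^2(\sigma)}=\int_0^1\varrho Y^2\,ds\geq c
\]
uniformly in $l$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sumrule}]
Let $Y$ be a normalized real harmonic of degree $l$, and let $V_l=NS_n(l)$. Apply \eqref{eq:Stein} with $f=Y$ and $H=\fluct_n(Y)$. Since each particle has law $\sigma$,
\[
V_l=\frac Nb\,l(l+1)+\E[\mathcal{D}(Y)\fluct_n(Y)].
\]
The last term is at most $\sqrt{\gamma_lV_l}$ in absolute value. By Lemma \ref{lem:gamma}, there is $c>0$ such that $\gamma_l\leq Cn^{-1/200}$ for $l\leq n^c$. For these $l$,
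\begin{equation}\label{eq:Vl}
V_l=\frac Nb\,l(l+1)\big(1+O(n^{-1/400})\big).
\end{equation}
Since $b=2Q+2m$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CLT}]
We first prove a uniform variance bound. On the round sphere, $\nabla^2h$ is the fluctuation measure $\sum_i\delta_{z_i}-N\sigma$. Hence $\int hY\,d\sigma=-\fluct_n(Y)/(l(l+1))$ for a harmonic $Y$ of degree $l\geq1$. By Parseval's identity, \eqref{eq:h} and Proposition \ref{prop:Lambda},
\[
\sum_{l\geq1}\frac{(2l+1)V_l}{l^2(l+1)^2}\leq\E\int(h^*-h)^2\,d\sigma\leq C\log^2n.
\]
Thus $V_l\leq Cl^4$ for $l>n^c$. By \eqref{eq:Vl}, the same bound holds for $l\leq n^c$. Therefore
\begin{equation}\label{eq:uniform}
\Var X(f)\leq C\|\nabla^2f\|^2_{L^2(\sigma)}
\end{equation}
for all large $n$. Finite sums of spherical harmonics are dense in $H^2(\mathbb{S}^2)$. By \eqref{eq:uniform}, it therefore suffices to prove the theorem for such a sum $f$.

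For such $f$, the variance converges to $\nu\|f\|^2_{H^1}$ by \eqref{eq:Vl}, because $N/b\to\nu$. Moreover, $\E\,\mathcal{D}(f)^2\to0$ by Lemma \ref{lem:gamma}. Let $\phi_n(t)=\E e^{it\fluct_n(f)}$. By \eqref{eq:Stein},
\[
\phi_n'(t)=i\,\E\big[\mathcal{S}(f)e^{it\fluct_n(f)}\big]+o(1)=-t\,\E\Big[\frac{X(|\nabla f|^2)}b\,e^{it\fluct_n(f)}\Big]+o(1).
\]
By \eqref{eq:uniform}, the random variable $X(|\nabla f|^2)/b$ converges in $L^2$ to $\nu\|f\|^2_{H^1}$. Hence
\[
\phi_n'(t)=-t\,\nu\|f\|^2_{H^1}\,\phi_n(t)+o(1),
\]
uniformly for bounded $t$. Since $\phi_n(0)=1$, we conclude that
\[
\phi_n(t)\longrightarrow\exp\Big(-\frac\nu2\|f\|_{H^1}^2t^2\Big).\qedhere
\]
\end{proof}

\end{document}
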